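# Global well-posedness of master equations for deterministic monotone mean field games with local congestion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global in time classical solutions to the master equation of mean field games on the torus, with no noise of any kind, under the Lasry–Lions monotonicity condition. The game need not be potential, the costs need not be convex in the state, and the dimension and the size of the data are arbitrary. Shocks are prevented by a local congestion cost $g(\mu(q))$ with $g(0+)=-\infty$, such as $\varepsilon\log\mu(q)$ for any $\varepsilon>0$. The solution is infinitely differentiable with respect to the density, and it is the only semi-monotone classical solution. For costs bounded from below, such as $\mu(q)^\gamma$, the solution stays classical until vacuum forms.

## Introduction

This paper concerns the deterministic master equation on $\mathbb T:=\mathbb R^d/\mathbb Z^d$,

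$$
\partial_tu+H(q,D_qu)+\mathcal N_\mu[u]=g(\mu(q))+f(q,\mu),\qquad u(0,\cdot,\cdot)=u_0. \tag{0.1}
$$

Here $t$ is the time left to play, $q$ is the state of an agent and $\mu$ is the density of the population. The costs $f$ and $u_0$ are nonlocal in $\mu$, while $g$ acts on the value of the density at $q$. The transport term is the derivative of $u$ along the optimal motion of the population:

$$
\mathcal N_\mu[u](t,q):=D_\mu u(t,q,\mu)\big[-\operatorname{div}\big(\mu\,H_p(\cdot,D_qu(t,\cdot,\mu))\big)\big].
$$

When $u$ has a Wasserstein gradient, this equals the usual expression $\int\nabla_wu\cdot H_p\,d\mu$.

Two structural conditions dominate the global theory. The first is the monotonicity condition of Lasry and Lions [LL]. It yields classical solutions in the presence of nondegenerate individual noise [CDLL, CCD]. The second is displacement convexity. Gangbo and Mészáros [GM] showed that it yields classical solutions for potential games without noise. Their result has since been extended to non-potential games, common noise, nonlinear dynamics and hidden forms of monotonicity [GMMZ, BMM, BWYY, BM].

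The remaining case is that of deterministic games under the Lasry–Lions condition. Classical solutions exist for short times [GS, Ma], and there is a theory of continuous weak solutions [CS]. Global regularity is false in general: [GM, Appendix B.4] gives smooth monotone data which produce a shock. All these results concern couplings which are smoothing in the measure. Local couplings were treated in [AM], with noise and for short times. To our knowledge, no classical solution of a noiseless master equation with a local coupling was known.

We show that local congestion does the work of the noise. The starting point is an observation of Lions [L]: when $g'>0$, eliminating the density from the mean field game system gives an elliptic equation in space and time. Muñoz [M1, M2] used this to construct smooth equilibria when $g(0+)=-\infty$ and the terminal cost is local and strictly increasing in the density. Porretta [P] treated planning problems. These works concern the system with local data, and do not address the master equation.

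### Summary of our main results

Theorem 3.3 is the main result. In a model case it says the following. Let

$$
H=\tfrac12|p|^2,\qquad g(m)=\varepsilon\log m+am^\gamma,\qquad \varepsilon,\gamma>0,\quad a\ge0,
$$

and let $f,u_0$ be any smooth Lasry–Lions monotone costs. Then (0.1) has a classical solution for all $t\geq0$ and all positive densities with Hölder continuous gradient. This solution is smooth in $(t,\mu)$ and monotone. It is unique among classical solutions satisfying a one-sided bound which is weaker than monotonicity.

The theorem covers a class of uniformly convex Hamiltonians of quadratic growth. It also covers every smooth $g$ with $g'>0$ and range $\mathbb R$, subject to a condition which excludes oscillations at the two ends.

There are three difficulties.

1. The gradient estimates in [L, M1] begin with a maximum principle for the time derivative of the value function, which holds because the system is autonomous. A nonlocal coupling destroys this. It acts as an unknown potential whose time derivative is a priori only square integrable. We overcome this in Lemma 2.4 and Proposition 2.5.
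2. The initial condition in (0.1) requires second derivative bounds which are uniform as the horizon shrinks to zero.
3. The field $D_qu$ is not Lipschitz for the Wasserstein distance (Remark 3.4), and the continuity equation driven by a candidate solution loses a derivative. The usual proof of uniqueness solves this equation. We use a relative energy instead.

For potential games we obtain a smooth solution of the associated Hamilton–Jacobi equation (Corollary 4.1). When $g(0+)>-\infty$, vacuum is the only obstruction to classical solvability (Theorem 4.2), and this obstruction does occur (Proposition A.1).

Our results complement the theorem of [GM] and do not contain it. We work on the torus and with positive densities, and we do not treat common noise or $N$-player games.

Section 1 lists the assumptions and introduces the characteristic system. Section 2 contains the a priori estimates, and Section 3 the proof of the main theorem. Section 4 and Appendix A contain the complements just described.

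## 1. Preliminaries

We write $D,\operatorname{div}$ for derivatives in space and $\nabla,\operatorname{Div}$ for derivatives in space and time. We set $Q_t:=[0,t]\times\mathbb T$ and $\langle p\rangle:=(1+|p|^2)^{1/2}$. Integrals without a domain are over $\mathbb T$. A subscript $0$ on a function space indicates zero spatial mean.

For $\alpha\in(0,1)$, let $\mathcal P^{1,\alpha}$ be the set of positive probability densities of class $C^{1,\alpha}$. It is open in $1+C^{1,\alpha}_0(\mathbb T)$, and $D_\mu$ denotes the Fréchet derivative on it. We set $\mathcal P:=\bigcup_\alpha\mathcal P^{1,\alpha}$ and $\mathcal P^\infty:=\mathcal P\cap C^\infty$.

### 1.1. Assumptions

The Hamiltonian $H$ is smooth, and for some $\kappa\ge1$:

**(H1)** $\kappa^{-1}I\le H_{pp}\le\kappa I$.

**(H2)** $|H_q|+|H_{qq}|\le\kappa\langle p\rangle$ and $|H_{pq}|+|H_{pqq}|+\langle p\rangle|H_{ppq}|+(1+|H_q|)|H_{ppp}|\le\kappa$.

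The costs satisfy the following conditions.

**(H3)** The functions $f$ and $u_0$ are defined for all probability measures and have flat derivatives $\delta^j/\delta\mu^j$ of all orders $j\ge0$. These are smooth in the space variables, and all their space derivatives are jointly continuous for the weak topology.

**(H4)** $g\in C^\infty(0,\infty)$, $g'>0$ and $g(+\infty)=+\infty$. Define $\chi$ and $c$ on the range of $g$ by
$$\chi(g(m)):=mg'(m),\qquad c:=\sqrt\chi .$$
As $|r|\to\infty$ in that range, $c(r)=o(|r|)$ and $|rc'(r)|=O(1+c(r))$.

**(H5)** For all $\mu,\nu\in\mathcal P$,
$$
\int\big(g(\mu)+f(\cdot,\mu)-g(\nu)-f(\cdot,\nu)\big)(\mu-\nu)\ge0,\qquad \int\big(u_0(\cdot,\mu)-u_0(\cdot,\nu)\big)(\mu-\nu)\ge0 .
$$

**(H6)** $g(0+)=-\infty$.

Under (H4) and (H6) we have, on all of $\mathbb R$,

$$
|c'(r)|\le C\,\frac{1+c(r)}{1+|r|},\qquad \lim_{|r|\to\infty}c'(r)=0,\qquad \int_0^\infty\frac{dr}{1+\chi(\pm r)}=\infty. \tag{1.1}
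$$

The first two statements are immediate. The first implies that $1+\chi$ changes by a bounded factor on intervals of bounded length, and on the intervals between $r$ and $2r$. For the third, note that $dr/\chi=dm/m$, so $\int_0^\infty dr/\chi(\pm r)=\infty$. This settles the case in which $\chi(\pm r)\ge1$ for large $r$. Otherwise $\chi(\pm\cdot)$ is bounded on a sequence of intervals $[r_n,2r_n]$ with $r_n\to\infty$, and the integral diverges again.

### 1.2. Examples of data functions

Conditions (H1)–(H2) hold for $H=\frac12|p|^2+b(q)\cdot p$ with $b$ smooth. They also hold for every smooth $H(p)$ satisfying (H1) with bounded third derivatives.

For $f$ or $u_0$ one may take $V(q)+\Phi*\mu(q)$, with $V,\Phi$ smooth and $\operatorname{Re}\hat\Phi\ge0$. The function $V$ is arbitrary, and the game is not potential unless $\Phi$ is even. If $mg'(m)\ge\varepsilon$, Pinsker's inequality also allows any smooth kernel with $\|\Phi\|_\infty\le\varepsilon$ in $f$.

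**Remark 1.1.** The conditions on $c$ in (H4) are automatic if $g$ is built from finitely many algebraic operations, exponentials and logarithms. By o-minimality [W], the functions $c$, $c/|r|$, $rc'$ and $rc'/c$ then have limits, possibly infinite, at each infinite end of the range. Since $\int dr/c^2$ diverges there, $c/|r|\to0$. If $c$ is bounded, it is eventually monotone, so $c'$ is integrable and $rc'\to0$. If $c\to\infty$, l'Hôpital's rule gives $\lim rc'/c=\lim\log c/\log|r|\in[0,1]$.

### 1.3. The characteristic system

For $t>0$ and $\mu\in\mathcal P^{1,\alpha}$, consider on $Q_t$ the system

$$
\begin{cases}
\partial_s\varphi+H(q,D\varphi)=g(\sigma)+f(q,\sigma_s),\\
\partial_s\sigma+\operatorname{div}(\sigma H_p(q,D\varphi))=0,\\
\varphi(0,\cdot)=u_0(\cdot,\sigma_0),\qquad\sigma_t=\mu,
\end{cases}\tag{1.2}
$$

where $\sigma_s:=\sigma(s,\cdot)$. By a *solution* we mean a pair $(\varphi,\sigma)\in C^{2,\alpha}(Q_t)\times C^{1,\alpha}(Q_t)$ with $\sigma>0$. Given a solution, we set

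$$
\begin{gathered}
F:=f(q,\sigma_s),\quad G:=u_0(q,\sigma_0),\quad r:=g(\sigma),\quad \Psi:=r+F,\\
p:=D\varphi,\quad v:=H_p(q,p),\quad E:=H(q,p),\quad \ell:=p\cdot v-E,\\
\mathfrak D:=\partial_s+v\cdot D,\quad N:=(\partial_jv_i)_{ij},\quad \Theta:=\operatorname{div}v,\quad k(s):=1+\int\sigma|v| .
\end{gathered}
$$

The functions $\chi$ and $c$ are evaluated at $r$ unless stated otherwise. By (H1),

$$
|p|^2/C-C\le E\le C\langle p\rangle^2,\qquad \ell\ge|p|^2/(2\kappa)-C .
$$

All space derivatives of $F$ and $G$ are bounded in terms of the data. The continuity equation gives

$$
\partial_sF=\int D_y\frac{\delta f}{\delta\mu}(q,\sigma_s,y)\cdot v\,\sigma\,dy,\qquad\text{so}\quad |\partial_sD^jF|\le C_j\,k(s). \tag{1.3}
$$

It also gives $\mathfrak Dr=-\chi\Theta$. Substituting $r=\partial_s\varphi+E-F$ yields Lions' elliptic equation

$$
\partial_s^2\varphi+2v\cdot D\partial_s\varphi+D^2\varphi\,v\cdot v+\chi\operatorname{tr}(H_{pp}D^2\varphi+H_{pq})+v\cdot(H_q-DF)-\partial_sF=0. \tag{1.4}
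$$

The boundary condition at $s=0$ is $\varphi=G$. At $s=t$ it is the oblique condition $\partial_s\varphi+H(q,D\varphi)=g(\mu)+F$.

**Lemma 1.2.** *Assume (H1)–(H4).*

*(i) Every solution is smooth on $[0,t)\times\mathbb T$. It is smooth on $Q_t$ if $\mu\in\mathcal P^\infty$.*

*(ii) Assume also (H5). If $(\varphi,\sigma)$ and $(\bar\varphi,\bar\sigma)$ are solutions with data $\mu$ and $\bar\mu$, then $\int(\varphi-\bar\varphi)(t)\,(\mu-\bar\mu)\ge0$. If $\mu=\bar\mu$, the two solutions coincide.*

*Proof.* (i) Suppose $(\varphi,\sigma)\in C^{j+1,\alpha}\times C^{j,\alpha}$ on a time interval. By (1.3), the coefficients of (1.4) are $C^{j,\alpha}$ there. Schauder theory, applied to tangential difference quotients near the boundary, gives $\varphi\in C^{j+2,\alpha}$. Then $\sigma=g^{-1}(\partial_s\varphi+E-F)\in C^{j+1,\alpha}$, and we iterate.

(ii) The computation of [LL], together with (H1), gives

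$$
\frac d{ds}\int(\varphi-\bar\varphi)(\sigma-\bar\sigma)\ge\int(\Psi-\bar\Psi)(\sigma-\bar\sigma)+\frac1{2\kappa}\int(\sigma+\bar\sigma)|p-\bar p|^2 .
$$

By (H5), the first term on the right is nonnegative, and so is the differentiated quantity at $s=0$. This proves the inequality. If $\mu=\bar\mu$, we get $p=\bar p$. The continuity equation then gives $\sigma=\bar\sigma$, and the first equation gives $\varphi=\bar\varphi$. ∎

## 2. Regularity estimates for the characteristic system

In this section we assume (H1)–(H4) and (H6). Monotonicity is not used. We fix $T,M>0$ and a solution of (1.2) with $t\le T$ and $\|\log\mu\|_{C^{1,\alpha}}\le M$. Constants depend on $d,\alpha,T,M,g$ and on bounds for $H,f,u_0$. They do not depend on $t$.

**Theorem 2.1.** *We have*
$$
\|\varphi\|_{C^2(Q_t)}+\|\log\sigma\|_{C^1(Q_t)}+t^\alpha\big([\nabla^2\varphi]_\alpha+[\nabla\sigma]_\alpha\big)\le C .
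$$

**Remark 2.2.** The main point is to bound $D\varphi$. Adding a convex function of $\varphi$ to $E$ produces the good term $(\mathfrak D\varphi)^2=(r+F+\ell)^2$ in Bernstein's method. This term is useless where the density is so low that $r\approx-\ell$. We therefore show first that $r$ is not very negative where $E$ is nearly maximal. This two-step scheme comes from [L, M1].

In those works the first step is the maximum principle for $-\partial_s\varphi=E-r-F$. We use instead $E-r/2-\tilde F$, where $\tilde F$ is a mollification of $F$ in time. The factor $1/2$ leaves coercive terms, and subtracting $\tilde F$ nearly cancels the critical term $D^2F\,v\cdot v$.

### 2.1. Energy and barriers

**Lemma 2.3.** *We have $\int_0^tk^2\,ds\le C$ and $|\varphi(s,\cdot)-G|\le Cs$. In particular $\varphi$ is bounded, and $|r|\le C$ for $s\in\{0,t\}$.*

*Proof.* We have $\frac d{ds}\int\varphi\sigma=\int\sigma(\Psi+\ell)$ and $\frac d{ds}\int\varphi\mu=\int\mu(\Psi-E)$. Therefore

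$$
\int_0^t\!\!\int\big(\sigma\ell+\mu E+(\sigma-\mu)(g(\sigma)+F)\big)\,ds=-\int G(\sigma_0-\mu).
$$

Since $(\sigma-\mu)g(\sigma)\ge(\sigma-\mu)g(\mu)$, we get $\int_0^t\!\int\sigma|p|^2\le C$. This bounds $\int_0^tk^2$.

Let $\beta$ solve $-\beta'=C_0k\,(1+\chi(\beta))$ with $\beta(t)=C_0$. By (1.1), $\beta$ exists on $[0,t]$ and is bounded in terms of $C_0$. Suppose that $\varphi-G-\int_0^s\beta$ has a positive maximum. At that point $s>0$ and $p=DG$.

If $s=t$, then $\partial_s\varphi\ge C_0$. For $C_0$ large this contradicts the oblique condition.

If $s<t$, then $\partial_s\varphi=\beta$ and $|r-\beta|\le C$. The second order condition and (1.4) give $0\le\beta'+Ck(1+\chi(\beta))$, with $C$ independent of $C_0$. This is false for $C_0>C$.

The lower barrier is built in the same way from $\chi(-\beta)$. Finally, $\partial_s\varphi$ and $p$ are bounded at $s=0$, so $r$ is bounded there, and $r=g(\mu)$ at $s=t$. ∎

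### 2.2. A Bernstein inequality

Let $K_0$ be the bound for $|\varphi|$ just obtained. For $\delta\in(0,1]$ set $\psi(z):=\frac\delta2(z-K_0-1)^2$. On the range of $\varphi$ we have $-C\delta\le\psi'\le-\delta$ and $\psi''=\delta$.

Extend $F$ outside $[0,t]$ by its values at the endpoints, and let $\tilde F$ be its mollification in $s$ at scale $\delta^2$. The space derivatives of $\tilde F$ are bounded independently of $\delta$. By (1.3), Lemma 2.3 and the Cauchy–Schwarz inequality,

$$
|D^2(F-\tilde F)|\le C\delta,\qquad|\partial_s\tilde F|+|\partial_s^2\tilde F|+|D\partial_s\tilde F|\le C_\delta . \tag{2.1}
$$

Only constants written $C_\delta$ may depend on $\delta$. For $|\lambda|\le\frac12$ and $\omega\in C^2([0,t])$, set

$$
W:=E-\lambda r-\tilde F+\psi(\varphi)+\omega(s),\qquad Z:=\mathfrak D\varphi=r+F+\ell .
$$

**Lemma 2.4.** *There are $\delta_0,C_1>0$ such that, if $\delta\le\delta_0$, then at any maximum point of $W$ with $0<s<t$,*

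$$
\omega''+\frac\delta{2\kappa}\big(Z^2+\chi|p|^2\big)\le C_1\Big(\delta\langle p\rangle^2+k\langle p\rangle+\chi\langle p\rangle+(c')^2\big(\langle p\rangle^2+(\omega')^2\big)\Big)+C_\delta\langle p\rangle . \tag{2.2}
$$

*The constants do not depend on $\lambda$ or $\omega$.*

*Proof.* **Step 1. Identities.** Set

$$
\Gamma:=H_{pp}H_q-H_{pq}v,\qquad R:=\operatorname{tr}N^2+\operatorname{div}\Gamma,\qquad \mathcal Aw:=\mathfrak D^2w+\chi\operatorname{div}(H_{pp}Dw).
$$

Differentiating the first equation of (1.2) gives $\mathfrak Dp=D\Psi-H_q$. Moreover $N=H_{pp}D^2\varphi+H_{pq}$ and $DE=H_q+D^2\varphi\,v$. Hence

$$
\mathfrak DE=v\cdot D\Psi,\qquad\mathfrak Dv=H_{pp}D\Psi-\Gamma,\qquad Nv=H_{pp}DE-\Gamma,\qquad \mathfrak D\ell=p\cdot\mathfrak Dv-H_q\cdot v. \tag{2.3}
$$

The divergences of the second and third identities are

$$
\mathfrak D\Theta=\operatorname{div}(H_{pp}D\Psi)-R,\qquad v\cdot D\Theta=\operatorname{div}(H_{pp}DE)-R. \tag{2.4}
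$$

Since $\mathfrak DDw=D\mathfrak Dw-N^\top Dw$, (2.3) gives

$$
\mathfrak D^2E=H_{pp}D\Psi\cdot(D\Psi-DE)+v\cdot D\mathfrak D\Psi .
$$

We insert $\mathfrak D\Psi=-\chi\Theta+\mathfrak DF$ here, apply $\mathfrak D$ to $\mathfrak Dr=-\chi\Theta$, and use (2.4). The result is

$$
\begin{aligned}
\mathcal AE&=H_{pp}D\Psi\cdot(D\Psi-DE)+\chi R-\chi'\Theta\,v\cdot Dr+v\cdot D\mathfrak DF,\\
\mathcal Ar&=\chi R-\chi'\Theta\,\mathfrak Dr-\chi\operatorname{div}(H_{pp}DF).
\end{aligned}
$$

Therefore $\mathcal AW=\omega''+I_1+\dots+I_5$, where

$$
\begin{aligned}
I_1&:=H_{pp}D\Psi\cdot(D\Psi-DE),\\
I_2&:=(1-\lambda)\chi R,\\
I_3&:=-\chi'\Theta\,(v\cdot Dr-\lambda\mathfrak Dr),\\
I_4&:=v\cdot D\mathfrak DF-\mathfrak D^2\tilde F+\chi\operatorname{div}\big(H_{pp}D(\lambda F-\tilde F)\big),\\
I_5&:=\delta\big(Z^2+\chi H_{pp}p\cdot p\big)+\psi'\mathcal A\varphi .
\end{aligned}
$$

**Step 2. Estimates at the maximum.** At the maximum point, $\mathcal AW\le0$, $DW=0$ and $\mathfrak DW=0$. The last two conditions read

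$$
DE=\lambda Dr+D\tilde F-\psi'p,\qquad v\cdot Dr-\lambda\mathfrak Dr=\mathfrak D\tilde F-v\cdot DF-\psi'Z-\omega' . \tag{2.5}
$$

Let $X:=|D^2\varphi|$ and $Y:=|Dr|$. By (H1)–(H2),

$$
|\Gamma|\le C\langle p\rangle,\qquad|\operatorname{div}\Gamma|\le C(\langle p\rangle+X),\qquad|\Theta|+|D[H_{pp}(q,p)]|\le C(1+X).
$$

Also $\operatorname{tr}\big((H_{pp}D^2\varphi)^2\big)\ge\kappa^{-2}X^2$. With (2.5) we obtain, for some $a_0>0$,

$$
I_1\ge\frac{Y^2}{2\kappa}-C(1+Y)(1+\delta\langle p\rangle),\qquad I_2\ge a_0\chi X^2-C\chi\langle p\rangle .
$$

Since $\chi'=2cc'$ and $c'$ is bounded, (2.5) and Young's inequality give

$$
|I_3|\le\tfrac{a_0}2\chi(1+X^2)+C(c')^2\big(\langle p\rangle^2+\delta^2Z^2+(\omega')^2\big)+C_\delta .
$$

The first two terms of $I_4$ add up to

$$
D^2(F-\tilde F)v\cdot v+v\cdot D\partial_sF-\partial_s^2\tilde F-2v\cdot D\partial_s\tilde F+Nv\cdot DF-\mathfrak Dv\cdot D\tilde F .
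$$

By (2.3) and (2.5), $|Nv|+|\mathfrak Dv|\le C(Y+\langle p\rangle)$. Using (1.3) and (2.1), we find

$$
|I_4|\le C\big(\delta\langle p\rangle^2+k\langle p\rangle+Y+\chi(1+X)\big)+C_\delta\langle p\rangle .
$$

Finally, $\mathfrak D^2\varphi=-\chi\Theta+\mathfrak DF+\mathfrak D\ell$, so

$$
I_5\ge\frac\delta\kappa\big(Z^2+\chi|p|^2\big)-C\delta\big(\langle p\rangle^2+\langle p\rangle Y+k+\chi\langle p\rangle(1+X)\big).
$$

We add these estimates and absorb the terms linear in $X$ and $Y$ by Young's inequality. Apart from terms already present in (2.2), this leaves the error $C\delta^2(Z^2+\chi|p|^2)$. For small $\delta$ it is absorbed by half of the positive part of $I_5$. ∎

### 2.3. Bounds on the gradient and on the density

**Proposition 2.5.** *We have $|\nabla\varphi|+|\log\sigma|\le C$ on $Q_t$.*

*Proof.* Let $A:=\max_{Q_t}E$. We may assume that $A$ is large in Steps 1 and 2, since otherwise $p$ is bounded. Then $\langle p\rangle^2\le CA$.

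**Step 1.** *There is $C_2$, independent of $\delta\le\delta_0$, such that for $A\ge C_\delta$,*

$$
E-r/2\le(1+C_2\delta)A\quad\text{on }Q_t. \tag{2.6}
$$

Take $\lambda=\frac12$, and define $\omega$ by

$$
\omega''=C_3(\delta A+\sqrt A\,k),\qquad \omega(0)=\omega'(0)=0,
$$

with $C_3$ to be chosen. For large $A$ we have $0\le\omega,\omega'\le CC_3\delta A$. Consider a maximum point of $W$. If $r\ge-\delta A$ there, (2.6) follows from the definition of $W$.

Suppose instead that $r<-\delta A$. By Lemma 2.3, the point is interior when $A$ is large. By (1.1), at this point

$$
(c')^2\le\delta,\qquad (c')^2(\omega')^2\le CC_3^2(1+\chi).
$$

The right side of (2.2) is therefore at most

$$
C_4(\delta A+\sqrt A\,k)+C(1+C_3^2)(1+\chi\langle p\rangle)+C_\delta\sqrt A,
$$

with $C_4$ independent of $C_3$ and $\delta$. Choose $C_3:=C_4+1$. For large $A$, (2.2) reduces to

$$
\delta\big(Z^2+\chi|p|^2\big)\le C\chi\langle p\rangle .
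$$

Since $\chi>0$, this gives first $|p|\le C_\delta$, and then $r^2\le C_\delta(1+\chi(r))$. By (H4), $|r|\le C_\delta$. This contradicts $r<-\delta A$ for large $A$.

**Step 2.** *$A$ is bounded.*

Take $\lambda=0$ and $\omega=0$. At a maximum point of $W$ we have $E\ge A-C$. Hence $|p|^2\ge a_1A$ and $\ell\ge a_1A$ there, for some $a_1>0$. By (2.6), also $r\ge-2C_2\delta A-C$. We now fix $\delta\le\delta_0$ with $4C_2\delta\le a_1$. For large $A$,

$$
Z\ge a_1A/4 .
$$

The point is not on $\{s=0\}$, because $p=DG$ is bounded there.

On $\{s=t\}$ we would have $\mathfrak DW\ge0$. There $D\Psi=Dg(\mu)+DF$ is bounded, so

$$
0\le v\cdot D\Psi-\mathfrak D\tilde F+\psi'Z\le C\sqrt A+C_\delta-\delta a_1A/4 .
$$

This is false for large $A$.

At an interior point we use (2.2). Since $|p|$ is large, the term $C_1\chi\langle p\rangle$ is absorbed by the left side. Since $k\le C\sqrt A$, we are left with $Z^2\le C_\delta A$. This is again false for large $A$.

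**Step 3.** *$r$ is bounded.*

Now $p$ and $k$ are bounded. Take $\lambda=\pm\frac12$ and $\omega=0$. At an interior maximum point of $W$, (2.2) gives $r^2\le C(1+\chi(r))$, hence $|r|\le C$. The same bound holds on the boundary by Lemma 2.3. So $W\le C$, which means $\mp r\le C$ on $Q_t$.

Since $g$ has range $\mathbb R$, $\log\sigma$ is bounded. So is $\partial_s\varphi=r+F-E$. ∎

### 2.4. Proof of Theorem 2.1

Set $B:=(1,v)$ and

$$
\mathbb A:=\frac{B\otimes B}{g'(\sigma)}+\sigma\begin{pmatrix}0&0\\0&H_{pp}\end{pmatrix}. \tag{2.7}
$$

By Proposition 2.5, this matrix is bounded and uniformly elliptic. Fix a space direction $j$ and let $w:=\partial_j(\varphi-G)$. We differentiate $\operatorname{Div}(\sigma B)=0$ and $\sigma_t=\mu$ in that direction, using $\sigma=g^{-1}(\partial_s\varphi+E-F)$. This gives

$$
\operatorname{Div}(\mathbb A\nabla w+e)=0,\qquad w=0\ \text{ at }s=0,\qquad(\mathbb A\nabla w+e)\cdot(1,0)=0\ \text{ at }s=t,
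$$

where the vector field

$$
e:=\frac{H_{q_j}-\partial_jF}{g'(\sigma)}B+\sigma\,(0,H_{pq_j})+\mathbb A\nabla\partial_jG-(\partial_j\mu,0)
$$

is bounded.

Put $\hat w(z):=w(tz)/t$. This function solves a problem of the same form on the fixed strip $S:=(0,1)\times\mathbb R^d$. Test it with $\hat w\exp(-\varrho|q-q_0|)$. For a small fixed $\varrho>0$, the Poincaré inequality in the time variable absorbs the terms in which the weight is differentiated. Thus $\hat w$ is bounded in $H^1$ on unit balls intersected with $S$, uniformly in their center and in $t$.

Reflect $\hat w$ oddly across the Dirichlet boundary and evenly across the conormal one. The De Giorgi–Nash–Moser theorem [GT, Chapter 8] and Caccioppoli's inequality give $\alpha'\in(0,\alpha]$ such that

$$
\int_{B_\rho\cap S}|\nabla\hat w|^2\le C\rho^{d-1+2\alpha'}\qquad\text{for all balls of radius }\rho\le1 .
$$

By (1.4), $|\partial_s^2\varphi|\le C(1+|\nabla D\varphi|)$. So $(\nabla^2\varphi)(tz)$ satisfies the same estimate. By Morrey's lemma, $z\mapsto\nabla\varphi(tz)$ is bounded in $C^{\alpha'}$.

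The functions $F$ and $DF$ are Lipschitz by (1.3). Hence the rescaled $\mathbb A$ and $e$ are bounded in $C^{\alpha'}$. The Schauder estimates for Dirichlet and conormal problems [GT, Chapter 8], [Li, Chapter 5] now bound $\nabla\hat w$. With (1.4), this bounds $\nabla^2\varphi$, and then $\nabla\sigma$.

The rescaled coefficients are therefore bounded in $C^\alpha$, and a second application bounds $\nabla\hat w$ in $C^\alpha$. By (1.3), $\partial_sF$ is now Lipschitz. The remaining Hölder bounds follow from (1.4) and the formula for $\sigma$. ∎

## 3. Global well-posedness of master equations

Throughout this section we assume (H1)–(H6).

### 3.1. Construction of the characteristics

**Proposition 3.1.** *For all $t>0$ and $\mu\in\mathcal P^{1,\alpha}$, the system (1.2) has a unique solution. After rescaling time to $[0,1]$, it depends on $(t,\mu)$ in a $C^\infty$ way, with values in $C^{2,\alpha}(Q_1)\times C^{1,\alpha}(Q_1)$.*

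*Proof.* Uniqueness is Lemma 1.2(ii).

**Step 1. The linearized system.** Fix a solution, and set

$$
J\xi:=\int\frac{\delta f}{\delta\mu}(q,\sigma_s,y)\,\xi(s,y)\,dy,\qquad J_0\xi:=\int\frac{\delta u_0}{\delta\mu}(q,\sigma_0,y)\,\xi(0,y)\,dy .
$$

For $\theta\in[0,1]$ define

$$
\mathcal L_\theta(\zeta,\xi):=\big(\mathfrak D\zeta-g'(\sigma)\xi-\theta J\xi,\ \ \partial_s\xi+\operatorname{div}(\xi v+\sigma H_{pp}D\zeta),\ \ \zeta(0)-\theta J_0\xi,\ \ \xi(t)\big).
$$

This operator maps $\mathcal X$ to $\mathcal Y$, where

$$
\mathcal X:=C^{2,\alpha}(Q_t)\times C^{1,\alpha}_0(Q_t),\qquad\mathcal Y:=C^{1,\alpha}(Q_t)\times C^\alpha_0(Q_t)\times C^{2,\alpha}(\mathbb T)\times C^{1,\alpha}_0(\mathbb T).
$$

The linearization of (1.2) is $\mathcal L_1$.

*Claim 1. $\mathcal L_0$ is an isomorphism.*

Given $(b_1,\dots,b_4)\in\mathcal Y$, we eliminate $\xi=(\mathfrak D\zeta-b_1)/g'(\sigma)$. With $\mathbb A$ as in (2.7), the problem becomes

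$$
\operatorname{Div}(\mathbb A\nabla\zeta)=b_2+\operatorname{Div}\big(b_1B/g'(\sigma)\big),\qquad\zeta(0)=b_3,\qquad B\cdot\nabla\zeta=b_1+g'(\mu)b_4\ \text{ at }s=t .
$$

The Dirichlet and oblique conditions are imposed on disjoint components of the boundary. Uniqueness follows from the maximum principle and Hopf's lemma. Schauder theory [GT, Chapter 6] then gives a solution in $C^{2,\alpha}$. The function $\xi$ has zero mean because $b_2$ and $b_4$ do.

*Claim 2. Each $\mathcal L_\theta$ is injective.*

On the kernel,

$$
\frac d{ds}\int\zeta\xi=\int\xi\,\big(g'(\sigma)\xi+\theta J\xi\big)+\int\sigma H_{pp}D\zeta\cdot D\zeta .
$$

By (H5) and $g'>0$, the first integral on the right is nonnegative. By (H5), $\int\zeta\xi\ge0$ at $s=0$, while this integral vanishes at $s=t$. Hence $D\zeta=0$. The second equation then gives $\xi=0$, and the first and third give $\zeta=0$.

*Claim 3. $\mathcal L_1$ is an isomorphism.*

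The operator $J$ is smoothing in $q$. To estimate $\partial_sJ\xi$, replace $\partial_s\xi$ by using the second component $b_2$ of $\mathcal L_\theta(\zeta,\xi)$, and integrate by parts in $y$. This gives

$$
\|J\xi\|_{C^{1,\alpha}}+\|J_0\xi\|_{C^{2,\alpha}}\le C\big(\|\xi\|_{C^\alpha}+\|\zeta\|_{C^{1,\alpha}}+\|b_2\|_{C^\alpha}\big).
$$

By Claim 1, uniformly in $\theta$,

$$
\|(\zeta,\xi)\|_{\mathcal X}\le C\big(\|\mathcal L_\theta(\zeta,\xi)\|_{\mathcal Y}+\|\zeta\|_{C^{1,\alpha}}+\|\xi\|_{C^\alpha}\big).
$$

The last two norms are compact relative to that of $\mathcal X$. By Claim 2 and the usual contradiction argument, they can be dropped, uniformly in $\theta\in[0,1]$. The linear method of continuity proves the claim.

**Step 2. Continuation.** Replace $(H,f,u_0,\mu)$ by

$$
\big((1-\theta)\tfrac12|p|^2+\theta H,\ \ \theta f,\ \ \theta u_0,\ \ 1-\theta+\theta\mu\big),\qquad\theta\in[0,1].
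$$

The assumptions hold uniformly in $\theta$. For $\theta=0$, the pair $\sigma=1$, $\varphi=g(1)s$ is a solution.

Rescale time to $[0,1]$. By (H3), the four equations in (1.2) define a $C^\infty$ map of $(\varphi,\sigma-1,t,\mu,\theta)$, where $(\varphi,\sigma-1)\in\mathcal X$ and $\sigma>0$, with values in $\mathcal Y$. By Step 1 and the implicit function theorem, the set of $\theta$ for which a solution exists is open. It is closed by Theorem 2.1 and the Arzelà–Ascoli theorem. So a solution exists for $\theta=1$.

The implicit function theorem and uniqueness give the smooth dependence on $(t,\mu)$. ∎

### 3.2. The scalar master equation

**Definition 3.2.** A function $u:[0,\infty)\times\mathbb T\times\mathcal P\to\mathbb R$ is a *classical solution* of (0.1) if the following hold for every $\alpha\in(0,1)$.

(a) The map $(t,\mu)\mapsto u(t,\cdot,\mu)$ is $C^1$ from $(0,\infty)\times\mathcal P^{1,\alpha}$ to $C^2(\mathbb T)$.

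(b) This map is continuous from $[0,\infty)\times\mathcal P^{1,\alpha}$ to $C^0(\mathbb T)$ and bounded in $C^2(\mathbb T)$ on compact sets. It equals $u_0$ at $t=0$.

(c) If $t>0$ and $\mu\in\mathcal P^\infty$, then $u(t,\cdot,\mu)$ is smooth and (0.1) holds at every $q$.

A classical solution is *semi-monotone* if, for each compact $\mathcal C\subset[0,\infty)\times\mathcal P^{1,\alpha}$, there is $C$ such that

$$
\int\xi\,D_\mu u(t,\cdot,\mu)[\xi]\ge-C\int|e|^2,\qquad\xi=\operatorname{div}e, \tag{3.1}
$$

for all smooth vector fields $e$ and all $(t,\mu)\in\mathcal C$ with $t>0$.

Condition (3.1) holds with $C=0$ when $u$ is Lasry–Lions monotone. It also holds when $D_q\nabla_wu$ exists and is bounded on such compact sets.

We can now state the main theorem.

**Theorem 3.3.** *Assume (H1)–(H6). Then the master equation (0.1) has a unique semi-monotone classical solution on $[0,\infty)\times\mathbb T\times\mathcal P$. It is given by*

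$$
u(t,q,\mu)=\varphi(t,q), \tag{3.2}
$$

*where $(\varphi,\sigma)$ solves (1.2). It is Lasry–Lions monotone. For every $\alpha\in(0,1)$, the map $(t,\mu)\mapsto u(t,\cdot,\mu)$ is $C^\infty$ from $(0,\infty)\times\mathcal P^{1,\alpha}$ to $C^{2,\alpha}(\mathbb T)$.*

*Proof.* **Existence.** Define $u$ by (3.2), and by $u_0$ at $t=0$. Proposition 3.1 gives the asserted smoothness, hence (a). Lemma 1.2(ii) gives monotonicity.

Theorem 2.1 gives the $C^2$ bound in (b). It also gives, locally uniformly in $\mu$,

$$
\|u(t,\cdot,\mu)-u_0(\cdot,\sigma_0)\|_\infty+\|\sigma_0-\mu\|_\infty\le Ct .
$$

This proves continuity at $t=0$.

Let $\mu\in\mathcal P^\infty$. By Lemma 1.2(i), $(\varphi,\sigma)$ is smooth on $Q_t$. Its restriction to $Q_s$ solves (1.2) with data $(s,\sigma_s)$. By uniqueness,

$$
u(s,\cdot,\sigma_s)=\varphi(s,\cdot),\qquad 0\le s\le t. \tag{3.3}
$$

The curve $s\mapsto\sigma_s$ is $C^1$ in $\mathcal P^{1,\alpha}$. Differentiating (3.3) at $s=t$ gives

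$$
\partial_tu+\mathcal N_\mu[u]=\partial_s\varphi(t,\cdot)=g(\mu)+f(\cdot,\mu)-H(\cdot,D_qu).
$$

This proves (c).

**Uniqueness.** Let $\bar u$ be a semi-monotone classical solution. Fix $t>0$ and $\mu\in\mathcal P^\infty$, and let $(\varphi,\sigma)$ solve (1.2). We evaluate $\bar u$ along this curve. Set

$$
z(s,\cdot):=\bar u(s,\cdot,\sigma_s)-\varphi(s,\cdot),\qquad\mathcal K_s:=D_\mu\bar u(s,\cdot,\sigma_s).
$$

Then $z\in C^1((0,t];C^2(\mathbb T))$, and each $z(s,\cdot)$ is smooth. By (b), $z$ is bounded in $C^2(\mathbb T)$ and tends to zero uniformly as $s\to0$. By interpolation, $Dz$ does too.

Let

$$
h(s,q,\eta):=H(q,p+\eta)-H(q,p)-v\cdot\eta,\qquad p=D\varphi(s,q).
$$

For bounded $\eta$, Taylor's formula and (H1) give

$$
|\eta|^2/C\le h\le C|\eta|^2,\qquad|h_\eta|\le C|\eta|,\qquad|h_s|+|h_q|\le C|\eta|^2. \tag{3.4}
$$

Evaluate $h$ and its derivatives at $\eta=Dz$, and write $\hat h(s,q):=h(s,q,Dz(s,q))$. Set $\xi:=\operatorname{div}(\sigma h_\eta)$. The chain rule, the equation for $\bar u$ and (1.2) give

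$$
\mathfrak Dz+\hat h=\mathcal K_s[\xi].
$$

Consequently $\mathfrak DDz=D\mathcal K_s[\xi]-D\hat h-N^\top Dz$. The relative energy $I(s):=\int\sigma\hat h$ therefore satisfies

$$
I'(s)=\int\sigma\big(h_s+v\cdot h_q-h_\eta\cdot N^\top Dz-h_\eta\cdot D\hat h\big)-\int\xi\,\mathcal K_s[\xi].
$$

Since $D^2z$ is bounded, $|D\hat h|\le C|Dz|$. By (3.4), the first integral is at most $CI$. By (3.1), applied with $e=\sigma h_\eta$ on the compact curve $\{(s,\sigma_s):0\le s\le t\}$, the last term is also at most $CI$.

As $I(0+)=0$, Grönwall's inequality gives $Dz=0$. Then $\xi=0$ and $\partial_sz=0$, so $z=0$. Thus $\bar u=u$ at smooth densities. Each $\mu\in\mathcal P^{1,\alpha}$ is a limit of smooth densities in $\mathcal P^{1,\alpha/2}$, so $\bar u=u$ everywhere. ∎

**Remark 3.4.** Let $H=\frac12|p|^2$, $f=u_0=0$, $\mu\equiv1$ and $c_*:=\sqrt{g'(1)}$. The linearized system is $\partial_s\zeta=c_*^2\xi$, $\partial_s\xi+\Delta\zeta=0$, with $\zeta(0)=0$. It gives

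$$
D_\mu u(t,\cdot,1)=c_*(-\Delta)^{-1/2}\tanh\big(c_*t(-\Delta)^{1/2}\big).
$$

The operator $e\mapsto D_q D_\mu u[-\operatorname{div}e]$ is thus of order one, and is unbounded on $L^2$. In particular, the lift of $D_qu$ to square integrable random variables is not Lipschitz. Such a Lipschitz bound is the starting point of [GM].

## 4. Further implications of the scalar master equation

### 4.1. Potential games

Let $L(q,\cdot)$ be the Legendre transform of $H(q,\cdot)$, and let $\mathcal G$ be a primitive of $g$.

**Corollary 4.1.** *Assume (H1)–(H6), with $f=\delta\mathcal F/\delta\mu$ and $u_0=\delta\mathcal U_0/\delta\mu$. Let*

$$
\mathcal U(t,\mu):=\mathcal U_0(\sigma_0)+\int_0^t\Big(\int\big(\sigma L(q,v)+\mathcal G(\sigma)\big)+\mathcal F(\sigma_s)\Big)\,ds ,
$$

*where $(\varphi,\sigma)$ solves (1.2). Then $\mathcal U$ is $C^\infty$ on $(0,\infty)\times\mathcal P^{1,\alpha}$, its Wasserstein gradient is $D_qu$, and*

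$$
\partial_t\mathcal U+\int H(q,\nabla_w\mathcal U)\,\mu=\mathcal F(\mu)+\int\mathcal G(\mu).
$$

*Proof.* Smoothness follows from Proposition 3.1. Vary $\mu$ in a direction $\xi$, and let $\dot\sigma$ and $\dot\jmath$ be the resulting variations of $\sigma$ and $\sigma v$. The variation of $\sigma L(q,v)$ is $-E\dot\sigma+D\varphi\cdot\dot\jmath$. Since $\partial_s\dot\sigma+\operatorname{div}\dot\jmath=0$,

$$
D_\mu\mathcal U[\xi]=\int\varphi(0)\,\dot\sigma_0+\int_0^t\!\!\int\big(\partial_s\varphi\,\dot\sigma+D\varphi\cdot\dot\jmath\big)\,ds=\int u(t,\cdot,\mu)\,\xi .
$$

This identifies the gradient. For smooth $\mu$, the quantity $\mathcal U(s,\sigma_s)$ is the action accumulated on $[0,s]$. Differentiating at $s=t$ and using $E=p\cdot v-L(q,v)$ gives the equation. It extends to all $\mu\in\mathcal P$ by continuity. ∎

### 4.2. Congestion costs bounded from below

The next result applies, for instance, to $g(m)=m^\gamma$ with any $\gamma>0$.

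**Theorem 4.2.** *Assume (H1)–(H5), that $f$ itself is monotone, and that $g(0+)>-\infty$. Let $\mathcal O\subset(0,\infty)\times\mathcal P^{1,\alpha}$ be the set of $(t,\mu)$ for which (1.2) has a solution.*

*(i) The set $\mathcal O$ is open. For each $M$ there is $t_M>0$ such that $\mathcal O$ contains all $(t,\mu)$ with $t\le t_M$ and $\|\log\mu\|_{C^{1,\alpha}}\le M$.*

*(ii) On $\mathcal O$, the function (3.2) is $C^\infty$ with values in $C^{2,\alpha}(\mathbb T)$. It solves (0.1) at every point of $\mathcal O$ with $\mu$ smooth.*

*(iii) If $(t_j,\mu_j)\in\mathcal O$ converges to $(t,\mu)\in\big((0,\infty)\times\mathcal P^{1,\alpha}\big)\setminus\mathcal O$, then the corresponding densities satisfy $\min\sigma^j\to0$.*

*Proof.* Choose a smooth $g_n$ with $g_n'>0$ which equals $g$ on $[1/n,\infty)$ and equals $\log m$ plus a constant near $0$. Then (H1)–(H6) hold for $g_n$. Let $\sigma^{(n)}(t,\mu)$ be the density given by Proposition 3.1. By uniqueness,

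$$
\mathcal O=\bigcup_n\big\{(t,\mu):\min\sigma^{(n)}(t,\mu)>1/n\big\}.
$$

Each set in the union is open, and on it $u$ agrees with the solution given by Theorem 3.3 for $g_n$. Theorem 2.1 gives $|\sigma^{(n)}-\mu|\le C_{n,M}\,t$ for $t\le1$. This proves (i) and (ii).

If (iii) failed, we would have $\min\sigma^j\ge2/n$ for some $n$, along a subsequence. Then $\sigma^j=\sigma^{(n)}(t_j,\mu_j)$. By continuity $\min\sigma^{(n)}(t,\mu)\ge2/n$, so $(t,\mu)\in\mathcal O$, a contradiction. ∎

## Appendix A. Vacuum can form when $g$ is bounded from below

The following example shows that (H6) cannot be removed from Proposition 3.1.

**Proposition A.1.** *Assume (H4) and $g(0+)>-\infty$. Let $H=\frac12|p|^2$, $f=0$, $\mu\equiv1$ and $t>0$. Let $u_0=\Lambda V(q)$, where $V\ge0$ is smooth, vanishes on a nonempty open set and has maximum $1$. Then (1.2) has no solution for large $\Lambda$.*

*Proof.* Adding a constant, we may assume $g\ge0$. Suppose that a solution exists. Since $\mathfrak D\varphi=g(\sigma)+\frac12|p|^2\ge0$, we have $\max\varphi(t,\cdot)\ge\Lambda$. We bound this maximum independently of $\Lambda$.

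**Step 1.** *We have $\sigma\le(t/s)^{d+1}$.*

Let $\rho:=\log\sigma$ and $b(s):=(d+1)\log(t/s)$. We have $\mathfrak D\rho=-\Delta\varphi$, and (2.4) gives

$$
\mathfrak D^2\rho\ge(\mathfrak D\rho)^2/d-\Delta r .
$$

A positive maximum of $\rho-b$ would be interior. At that point $\Delta r\le0$, $\mathfrak D\rho=b'$ and $\mathfrak D^2\rho\le b''$. This would give $b''\ge(b')^2/d$, which is false.

**Step 2.** *We have $\min\varphi(t/2,\cdot)\le C$.*

Let $\nu_0$ be a smooth probability density supported in $\{V=0\}$, and solve $\Delta\pi=\nu_0-1$. Set

$$
\nu:=(1-s^2/t^2)\,\nu_0+s^2/t^2,\qquad j:=2st^{-2}D\pi .
$$

Then $\partial_s\nu+\operatorname{div}j=0$, and $|j|^2/\nu$ is bounded. Distinguishing the cases $\sigma\ge2\nu$ and $\sigma<2\nu$ gives $\nu g(\sigma)\le\frac12\sigma g(\sigma)+C$. Therefore

$$
\int\varphi(t)\le\int_0^t\!\!\int\Big(\nu g(\sigma)+\frac{|j|^2}{2\nu}\Big)\,ds\le\frac12\int_0^t\!\!\int\sigma g(\sigma)\,ds+C .
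$$

On the other hand, $s\mapsto\int\varphi\sigma$ is nonnegative at $s=0$ and has derivative at least $\int\sigma g(\sigma)\geq0$. Its value at $s=t$ is $\int\varphi(t)$. Hence $\int\varphi(t)\le2C$, and $\int\varphi\sigma\le2C$ at $s=t/2$.

**Step 3.** Join a minimum point of $\varphi(t/2,\cdot)$ to any point at time $t$ by a segment $x(s)$ of bounded speed. By Step 1,

$$
\frac d{ds}\varphi(s,x(s))\le g(2^{d+1})+\tfrac12|\dot x|^2 .
$$

So $\varphi(t,\cdot)\le C$ independently of $\Lambda$, a contradiction for large $\Lambda$. ∎
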